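\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\codim}{codim}
\newcommand{\framed}[1]{\par\medskip\noindent
  \fbox{\begin{minipage}{.97\linewidth}#1\end{minipage}}\par\medskip}

\begin{document}

\title{Lossless Rank Extractors and Condensers over Every Finite Field.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lossless rank condenser is a list of $(r+e)\times k$ matrices such that
each $r$-dimensional subspace of $\F^k$ is mapped injectively by a large
fraction of the list. For $e=0$ it is called an extractor. Over any fixed
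finite field, including $\F_2$, we construct explicit condensers of size
polynomial in $k$ with $e=o(r)+O(1)$, for all $r\le k$.

We also construct explicit extractors whose success probability is
arbitrarily close to that of a random matrix. Their size is
$k\rho^{(\log\log\rho)^{2+o(1)}}$, with $\rho$ of order $r\log k$. This is
$k^{1+o(1)}$ for $r\le k^{1/(\log\log k)^3}$, and slightly superpolynomial
when $r$ is a power of $k$.
\end{abstract}

\maketitle

\section{Introduction.}
\label{sec:intro}

Linear algebra has its own versions of the basic objects of
pseudorandomness, with dimension in the role of entropy. They are used in
affine extractors (see \cite{GR}), polynomial identity testing (see
\cite{FS}), list decoding (see \cite{GK}) and dimension expanders (see
\cite{FG}). One of the simplest is a list of $(r+e)\times k$ matrices over a
field $\F$ that preserves the dimension of $r$-dimensional subspaces. We say
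that the list has \emph{success probability} at least $\pi$ if, for every
$r$-dimensional $W\subset\F^k$, at least a fraction $\pi$ of its members are
injective on $W$. Such lists are called \emph{lossless rank condensers}, and
\emph{lossless rank extractors} when $e=0$.

Over $\F_q$ a uniformly random matrix is injective on $W$ with probability
at least
\[
\pi_q(e)=\prod_{i>e}(1-q^{-i}).
\]
By Hoeffding's inequality and a union bound over $W$, there are lists of size
$O_{q,\epsilon}(rk)$ with success probability at least $\pi_q(e)-\epsilon$.
So small fields are no obstacle to existence. The problem is to construct
such lists explicitly, with size polynomial in $k$, when $q$ is fixed. We
solve this problem for $e=o(r)+O(1)$ and all $r$, and for $e=0$ and
$r\le k^{1/(\log\log k)^3}$. For $e=0$ and larger $r$ we obtain lists of
nearly polynomial size.\footnote{We do not obtain polynomial size with $e=0$
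for all $r$. See section \ref{sec:binary} for what is left open.}

For comparison, recall the construction of Gabizon and Raz \cite{GR}. They use
the matrices $(\theta^{ij})$, $\theta\in\F$. The determinant of such a matrix
on $W$ is a nonzero polynomial in $\theta$ of degree at most $kr^2$, so most
values of $\theta$ work when $\F$ is large. Over a small field one can take
$\theta$ in an extension. This multiplies the number of rows by the degree of
the extension, which is of order $\log k$.

Our main step does not count zeros of polynomials. After a reduction we may
suppose that $W$ has dimension $n$ in a space of dimension $2n$, and we look
for a complement of $W$. We keep a partial flag of subspaces $F_t$, with
$\dim F_t=n-t$ and $|t|$ either zero or a power of two. The \emph{defect}
\[
c(t)=\dim(W\cap F_t)-\max(-t,0)
\]
measures how far $F_t$ is from general position with respect to $W$. Using
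very few random bits, and without knowing $W$, we can replace one member of
the flag while keeping its two neighbors. As long as the defects are not too
large, the new ones satisfy, with high probability,
\framed{\[
c(\pm t)\le c(\pm2t)+\tfrac1{64}\,c(\pm t/2),\qquad
c(0)\le\max\{c(\ell),c(-\ell)\}+\tfrac1{64}\,\ell .
\]}
\noindent
Here $F_{\pm\ell}$ are the neighbors of $F_0$. Each replacement makes an error
of constant relative size, but the error stays in the flag and is reduced by
later replacements. The same random bits serve at all scales $t$ at once.
After $O(\log n)$ rounds all defects vanish outside a very short window around
$t=0$, and in this window we can afford a truly random matrix.

For fixed $q$ and $\epsilon$ this gives two kinds of explicit lists. The
extractors of section \ref{sec:extractors} have, for any $e\ge0$,
\[
\text{success probability}\ \ge\pi_q(e)-\epsilon,\qquad
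\text{size}\ \le k\rho^{(\log\log\rho)^{2+o(1)}},\quad \rho=16+r\log k .
\]
The constant $\pi_q(e)$ is optimal. The condensers of section
\ref{sec:condensers} have
\[
\text{success probability}\ \ge1-\epsilon,\qquad
\text{size}\ \le k^{1+o(1)}r^5,\qquad
e\le r\,k^{-1/(\log\log k)^3}+O_\epsilon(1).
\]

Over large fields the bound of \cite{GR} was improved by Forbes and Shpilka
\cite{FS}. See \cite{FG} for the terminology and for the relation to the
subspace designs of \cite{GK}. Over small fields Guruswami, Xing and Yuan
\cite{GXY} construct subspace designs from function fields, with a logarithmic
loss. The closest earlier work known to us is that of Guo, Raj, Shangguan and
Zhang \cite{GRSZ}. For $r\ll k$ they obtain lossless rank extractors with
nearly optimal parameters over non-prime fields of size at least polynomial in
$r$, and weaker bounds over other fields. Here the field depends on neither
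$k$ nor $r$.

Two ideas in the proof come from elsewhere. Bounding dimensions through
leading terms and expanding sets of shifts is due to Dvir and Shpilka
\cite{DS}; see also \cite{BY}. Correcting the errors of approximate steps at
all scales simultaneously is the principle of the sorting network of Ajtai,
Koml\'os and Szemer\'edi \cite{AKS}, \cite{Pa}. The maps of section
\ref{sec:amplification} play the part of their approximate halvers.

\section{Seeds and Small-Bias Shifts.}
\label{sec:seeds}

Throughout, $\F=\F_q$ is a fixed finite field and $\log$ is the logarithm to
base $2$. Lists may have repetitions. A random object has \emph{seed length}
$d$ if it is a function of $d$ independent uniform bits. It is
\emph{explicit} if it can be computed from these bits in time polynomial in
the dimensions involved. A list is explicit if each member can be computed
from its index in polynomial time. Whenever we choose a basis, or a subspace
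of prescribed dimension, we do so by a fixed rule based on row reduction.

A random element $\sigma$ of $\Z/P$ is \emph{$\lambda$-biased} if
$|\E\chi(\sigma)|\le\lambda$ for all nontrivial characters $\chi$. The next
lemma is a standard case of the theorem of Alon and Roichman \cite{AR}, in the
algorithmic form of \cite{WX}. We include the proof.

\begin{lem}\label{lem:bias}
Let $P$ be prime and $0<\lambda\le1$. In time polynomial in $P/\lambda$ one can
construct a $\lambda$-biased $\sigma\in\Z/P$ with seed length
$O(\log(1/\lambda)+\log\log 4P)$.
\end{lem}

\begin{proof}
Let $h$ be the least power of two with $h\ge4\lambda^{-2}\ln(2P)$. For
$\sigma_1,\dots,\sigma_j\in\Z/P$ put
\[
\Phi_j=\sum_{\xi=1}^{P-1}2\cosh\Bigl(\lambda\sum_{i\le j}\cos(2\pi\xi\sigma_i/P)\Bigr).
\]
If $\sigma_j$ is uniform, each new cosine has mean zero and lies in $[-1,1]$,
so the mean of $\Phi_j$ is at most $\exp(\lambda^2/2)\Phi_{j-1}$. Trying all
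residues, with finite precision, we find $\sigma_j$ with
$\Phi_j\le\exp(3\lambda^2/4)\Phi_{j-1}$. Then
$\Phi_h\le2P\exp(3h\lambda^2/4)\le\exp(h\lambda^2)$, so each sum of $h$ cosines
has absolute value at most $h\lambda$. Take $\sigma$ uniform in the list
$\pm\sigma_1,\dots,\pm\sigma_h$.
\end{proof}

If $\sigma$ is $\lambda$-biased and $A,B\subset\Z/P$, then Fourier expansion,
the Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{eq:mixing}
\Bigl|\,\E\,|A\cap(B+\sigma)|-\frac{|A||B|}{P}\Bigr|\le\lambda\sqrt{|A||B|}.
\end{equation}
As $P$ is prime, $j\sigma$ is also $\lambda$-biased for every
$j\not\equiv0\pmod P$.

\section{Leading Terms and Small Subspaces.}
\label{sec:small}

Let $V_p$ be the space of polynomials in $\F[z]$ of degree less than $p$. For
a subspace $U\subset V_p$ let $\init(U)$ be the set of degrees of its nonzero
elements. By row reduction $|\init(U)|=\dim U$. The same holds for the leading
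terms of a subspace with respect to any ordered basis.

Let $P$ be prime, let $M\le P$, and let $\sigma\in\Z/P$ be $\lambda$-biased.
Write $[x]$ for the representative of $x\in\Z/P$ in $\{0,\dots,P-1\}$, and
define
\[
S\colon V_P^{\,M}\to V_{2P},\qquad
S(v_1,\dots,v_M)=\sum_{j=1}^Mz^{[j\sigma]}v_j .
\]

\begin{lem}\label{lem:small}
If $U\subset V_P^{\,M}$ has dimension $u$, then
\[
\E\dim(U\cap\ker S)\le M^2\Bigl(\frac uP+\lambda\Bigr)u .
\]
\end{lem}

\begin{proof}
Let $U_j$ be the projection of $U$ to the $j$th component and put
$A_j=\init(U_j)$. These sets have at most $u$ elements and do not depend on
$\sigma$.

Let $(j,d)$ denote the basis vector with $z^d$ in component $j$. Order these
vectors by the value of $d+[j\sigma]$, breaking ties by $j$. Suppose that
$(j,d)$ is the leading term of some $v\in U\cap\ker S$. Then
$d=\deg v_j\in A_j$. The coefficient of $z^{d+[j\sigma]}$ in $Sv$ is zero, so
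for some $j'\ne j$ the polynomial $z^{[j'\sigma]}v_{j'}$ also contains this
monomial. It contains no higher one, by the choice of $(j,d)$. Hence
$d+[j\sigma]=\deg v_{j'}+[j'\sigma]$, where $\deg v_{j'}\in A_{j'}$. Counting
leading terms, and reducing modulo $P$, we obtain
\[
\dim(U\cap\ker S)\le\sum_{j\ne j'}\bigl|A_j\cap(A_{j'}+(j'-j)\sigma)\bigr|.
\]
Now apply \eqref{eq:mixing} to each term.
\end{proof}

\section{Large Subspaces.}
\label{sec:large}

The map $S$ is almost injective on small subspaces. We also need a map that is
almost surjective on large ones. For $0<\eta\le1/2$ put
\begin{equation}\label{eq:DM}
D=\lceil64\eta^{-1}\ln(3/\eta)\rceil,\qquad M=\lceil2D/\eta\rceil .
\end{equation}
Given $p\ge1$, choose a prime $P$ with $2p<P\le4p$. Let
$\sigma_1,\dots,\sigma_D$ be $(\eta/40)$-biased elements of $\Z/P$ from Lemma
\ref{lem:bias}, represented by integers between $-P/2$ and $P/2$. Let
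$w_1,\dots,w_D$ be uniform in $\{0,1\}^M\subset\F^M$. All these choices are
independent.

For an integer $\sigma$ let $T_\sigma\colon V_p\to V_p$ multiply by $z^\sigma$
and then delete the monomials with exponents outside $\{0,\dots,p-1\}$. For
$w\in\F^M$ and $v\in V_p^{\,M}$ let $w\cdot v\in V_p$ be the linear combination
of the components of $v$ with coefficients $w$. Define
\[
R\colon V_p^{\,M}\to V_p,\qquad R(v)=\sum_{i=1}^DT_{\sigma_i}(w_i\cdot v).
\]
The seed length of $R$ is $\eta^{-O(1)}\log\log(4p)$.

\begin{lem}\label{lem:large}
If $K\subset V_p^{\,M}$ has dimension at least $\eta Mp$, then
$\E\dim R(K)\ge(1-\eta)p$.
\end{lem}

\begin{proof}
Put
\[
K^{(i)}=\{v\in K:\ w_j\cdot v=0\text{ for all }j\ne i\},\qquad
B_i=\init(w_i\cdot K^{(i)}).
\]
On $K^{(i)}$ we have $R(v)=T_{\sigma_i}(w_i\cdot v)$, so
\begin{equation}\label{eq:cover}
\init(R(K))\supset\{0,\dots,p-1\}\cap\bigcup_{i=1}^D(B_i+\sigma_i).
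\end{equation}

We first show that the $B_i$ are usually large. The space $K^{(i)}$ is
independent of $w_i$ and has dimension at least $\eta Mp-Dp\ge\eta Mp/2$.
Condition on $K^{(i)}$. For $0\le d<p$ consider the elements of $K^{(i)}$ all
of whose components have degree at most $d$, and let $\Lambda_d\subset\F^M$ be
the space of their coefficients of $z^d$. Then
$\sum_d\dim\Lambda_d=\dim K^{(i)}$. Call $d$ \emph{rich} if
$\dim\Lambda_d\ge\eta M/4$. Since $\dim\Lambda_d\le M$, there are at least
$\eta p/4$ rich values.

If $w_i\notin\Lambda_d^\perp$, then $d\in B_i$. The space $\Lambda_d^\perp$
projects injectively to some set of $M-\dim\Lambda_d$ coordinates, so it
contains at most $2^{M-\dim\Lambda_d}$ elements of $\{0,1\}^M$ (this
observation is from \cite{Od}). A rich $d$ is therefore missing from $B_i$ with
probability at most $2^{-\eta M/4}\le2^{-D/2}$. By Markov's inequality
$|B_i|\ge\eta p/8$ except with probability $2\cdot2^{-D/2}$. As
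$D\ge100/\eta$, this holds for all $i$ except with probability
$2D\,2^{-D/2}\le1/D\le\eta/3$.

Now fix $w_1,\dots,w_D$ such that all $|B_i|\ge\eta p/8$. Let
$Z_0=\{0,\dots,p-1\}$ and $Z_i=Z_{i-1}\setminus(B_i+\sigma_i)$. Since $P>2p$,
the size of $Z_{i-1}\cap(B_i+\sigma_i)$ is the same in $\Z$ and in $\Z/P$.
Condition on $Z_{i-1}$ and suppose $|Z_{i-1}|\ge\eta p/3$. Then
$\sqrt{|Z_{i-1}||B_i|}\ge\eta P/20$, and \eqref{eq:mixing} gives
\[
\E\,|Z_{i-1}\cap(B_i+\sigma_i)|\ge\frac{|Z_{i-1}||B_i|}{2P}\ge\frac\eta{64}|Z_{i-1}| .
\]
Let $Y_i=|Z_i|$ if $|Z_i|\ge\eta p/3$, and $Y_i=0$ otherwise. We have shown that
$\E Y_i\le(1-\eta/64)\E Y_{i-1}$. Hence $\E Y_D\le\eta p/3$ and
$\E|Z_D|\le2\eta p/3$. By \eqref{eq:cover}, $\dim R(K)\ge p-|Z_D|$. The excluded
choices of the $w_i$ cost at most another $\eta p/3$.
\end{proof}

\section{Maps with Small Loss.}
\label{sec:loss}

\begin{defn}
A random linear map $E\colon\F^n\to\F^s$ has \emph{loss} at most $\delta$ if,
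for every subspace $U\subset\F^n$,
\[
\E\dim E(U)\ge(1-\delta)\min(\dim U,s).
\]
\end{defn}

Stacking the maps of the last two sections covers subspaces of all dimensions.

\begin{lem}\label{lem:loss}
There is an absolute constant $C_0$ such that for $0<\delta\le1/2$ and
$\delta^{-C_0}\le s\le n\le2s$ there is an explicit random map
$E\colon\F^n\to\F^s$ with loss at most $\delta$ and seed length at most
$\delta^{-C_0}\log\log n$.
\end{lem}

\begin{proof}
Put $u_0=2^{-16}\delta^4s$ and $\eta=2^{-19}\delta^5$, so that
$4\eta s=\delta u_0/2$.

Choose a prime $P$ with $\delta s/16\le P\le\delta s/8$, and let
$M_1=\lceil n/P\rceil\le33/\delta$. Embed $\F^n$ in $V_P^{\,M_1}$ and let $S$ be
the map of section \ref{sec:small}, with $\lambda=\delta/(2M_1^2)$. Next let $M$
be given by \eqref{eq:DM}, let $p=\lceil n/M\rceil$, and embed $\F^n$ in
$V_p^{\,M}$. Let $R_1,\dots,R_G$ be independent copies of the map of section
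\ref{sec:large}, where $G=\lfloor(1-\delta/4)s/p\rfloor$. If $C_0$ is large
enough, then $P$ exists, $M_1\le P$ and $M\le n$. It follows that $Mp\le4s$,
that $p\le\delta s/4$, and that $Gp\ge(1-\delta/2)s$.

Let $E=(S,R_1,\dots,R_G)$. It has $2P+Gp\le s$ rows, and we add zero rows to get
$s$. Since $G\le M=\delta^{-O(1)}$, the seed length is as claimed for large
$C_0$.

Let $\dim U=u$. If $u\le u_0$, then $M_1^2u/P\le\delta/2$, and Lemma
\ref{lem:small} gives $\E\dim S(U)\ge(1-\delta)u$.

Suppose $u>u_0$. Put $K_0=U$ and $K_i=K_{i-1}\cap\ker R_i$. Let
$y_i=p-\dim R_i(K_{i-1})$ if $\dim K_{i-1}\ge\eta Mp$, and $y_i=0$ otherwise.
As $R_i$ is independent of $K_{i-1}$, Lemma \ref{lem:large} gives
\[
\E\sum_iy_i\le\eta Gp\le\eta s\le\tfrac\delta2\min(u,s).
\]
If $\dim K_G<\eta Mp$, then $\dim K_G\le4\eta s\le\delta u/2$. Otherwise every
$K_i$ has dimension at least $\eta Mp$, and $u-\dim K_G=Gp-\sum_iy_i$. In both
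cases
\[
\dim E(U)\ge u-\dim K_G\ge(1-\tfrac\delta2)\min(u,s)-\sum_iy_i .
\]
Taking expectations proves the lemma.
\end{proof}

\begin{lem}\label{lem:compose}
Let $E\colon\F^n\to\F^s$ and $E'\colon\F^s\to\F^{s'}$ be independent, with losses
at most $\delta$ and $\delta'$ in $[0,1]$, and let $s'\le s$. Then $E'E$ has loss
at most $\delta+\delta'$.
\end{lem}

\begin{proof}
Passing to a subspace of $U$, we may assume $\dim U\le s'$. Then
\[
\E\dim E'E(U)\ge(1-\delta')\,\E\dim E(U)\ge(1-\delta')(1-\delta)\dim U.\qedhere
\]
\end{proof}

\section{Amplification.}
\label{sec:amplification}

We will use many maps in succession, so we need a bound that holds with high
probability.

\begin{lem}\label{lem:amplify}
There is an absolute constant $C_1$ with the following property. Let $b\ge2$ be
an integer and let $C_1b^2\le s\le n\le4s$. Then there is an explicit random
map $E\colon\F^n\to\F^s$, with seed length $O(b(\log b)^{C_1}\log\log n)$, such
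that every subspace $U\subset\F^n$ satisfies
\begin{equation}\label{eq:success}
\dim E(U)\ge\tfrac{63}{64}\min(\dim U,s)
\end{equation}
with probability at least $1-2^{-b}$.
\end{lem}

\begin{proof}
Let $G=256b$, $p=\lfloor s/G\rfloor$ and $h=\lceil\log(n/p)\rceil=O(\log b)$.
For large $C_1$ we have $G\le s/256$ and $p\ge(2^{19}h)^{C_0}$. Compose $h$
independent maps from Lemma \ref{lem:loss}, each with loss at most
$2^{-19}/h$, along the dimensions $n,\,2^{h-1}p,\,\dots,\,2p,\,p$. By Lemma
\ref{lem:compose} the result is a map $\F^n\to\F^p$ with loss at most
$2^{-19}$. Let $E=(E_1,\dots,E_G)$ consist of independent copies of it,
followed by zero rows. The seed length is at most
$Gh(2^{19}h)^{C_0}\log\log n$, as required.

We may assume that $u=\dim U\le s$. Put $K_0=U$ and
$K_i=K_{i-1}\cap\ker E_i$. Call $i$ \emph{good} if
\[
\dim E_i(K_{i-1})\ge\tfrac{255}{256}\min(\dim K_{i-1},p),
\]
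and \emph{bad} otherwise. Given $E_1,\dots,E_{i-1}$, Markov's inequality shows
that $i$ is bad with probability at most $2^{-11}$. So the probability of $b$
or more bad indices is at most
$\binom Gb2^{-11b}\le(3\cdot256\cdot2^{-11})^b\le2^{-b}$.

Assume that fewer than $b$ indices are bad. If some good $i$ has
$\dim K_{i-1}\le p$, then $\dim K_G\le\dim K_i\le u/256$, and
\eqref{eq:success} holds. Otherwise each good index lowers the dimension by at
least $\frac{255}{256}p$, and
\[
\dim E(U)\ge(G-b)\tfrac{255}{256}\,p\ge\bigl(\tfrac{255}{256}\bigr)^3s\ge\tfrac{63}{64}\,s .\qedhere
\]
\end{proof}

\section{Flags, Defects and Moves.}
\label{sec:flags}

Let $V=\F^{2n}$. By a \emph{flag} we mean a family of subspaces $F_t\subset V$,
indexed by some set of integers between $-n$ and $n$, with $\dim F_t=n-t$ and
$F_t\supset F_{t'}$ for $t<t'$. For an $n$-dimensional subspace $W\subset V$
the \emph{defects} are
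\[
c(t)=\dim(W\cap F_t)-\max(-t,0).
\]
For $t\ge0$ we have
\begin{equation}\label{eq:dual}
c(t)=\dim(W\cap F_t),\qquad
c(-t)=\codim(W+F_{-t})=\dim(W^\perp\cap F_{-t}^\perp).
\end{equation}
In particular $c(\pm n)=0$ and $0\le c(\pm t)\le c(0)$. The annihilators
$F_{-t}^\perp$ form a flag in $V^*$. Passing to this flag and to $W^\perp$
interchanges $c(t)$ and $c(-t)$.

Fix $b\ge2$. Let $\alpha<\beta<\gamma$, with $\beta-\alpha\ge C_1b^2$ and
$\gamma-\alpha\le4(\beta-\alpha)$. Given $F_\alpha\supset F_\gamma$, the
\emph{move} $(\alpha,\beta,\gamma)$ produces a subspace $F_\beta$ between them.
To perform it, choose a basis of $F_\alpha/F_\gamma$, take the random map
\[
E\colon F_\alpha/F_\gamma\to\F^{\beta-\alpha}
\]
of Lemma \ref{lem:amplify}, and let $F_\beta/F_\gamma$ be a subspace of $\ker E$
of dimension $\gamma-\beta$. The \emph{dual move} does the same to the
annihilators, and so produces $F_{-\beta}$ between $F_{-\alpha}$ and
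$F_{-\gamma}$. Neither operation involves $W$.

Let $U$ be the image of $W\cap F_\alpha$ in $F_\alpha/F_\gamma$. We say that the
move \emph{succeeds} for $W$ if \eqref{eq:success} holds for this $U$. For a
dual move we use $W^\perp$ in the same way. If the seed of a move is
independent of its two input subspaces, the move succeeds with probability at
least $1-2^{-b}$.

\begin{lem}\label{lem:moves}
\leavevmode
\begin{enumerate}
\item Let $\alpha\ge0$. If the move $(\alpha,\beta,\gamma)$ succeeds and
$c(\alpha)\le\beta-\alpha$, then
\[
c(\beta)\le c(\gamma)+\tfrac1{64}\,c(\alpha).
\]
The same holds for the dual move, with $c(-t)$ in place of $c(t)$.
\item If the move $(-\ell,0,\ell)$ succeeds, then
\[
c(0)\le\max\{c(\ell),c(-\ell)\}+\tfrac1{64}\,\ell .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $s=\beta-\alpha$ and $u=\dim U=\dim(W\cap F_\alpha)-\dim(W\cap F_\gamma)$.
The map $W\cap F_\beta\to F_\alpha/F_\gamma$ has kernel $W\cap F_\gamma$, and its
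image lies in $U\cap\ker E$. So a successful move satisfies
\[
\dim(W\cap F_\beta)\le\dim(W\cap F_\gamma)+\max(u-s,0)+\tfrac1{64}\min(u,s).
\]
In part (1) we have $u=c(\alpha)-c(\gamma)\le s$, and the dual statement follows
from \eqref{eq:dual}. In part (2) we have $s=\ell$ and
$u=\ell+c(-\ell)-c(\ell)$.
\end{proof}

\section{Shrinking the Window.}
\label{sec:window}

Let $n=2^m\ge4$ and $0<\epsilon<1$. Put $b=\lceil\log(7m^2/\epsilon)\rceil$, and
let $\ell_0$ be the least power of two with $\ell_0\ge C_1b^2$. For a power of
two $\ell\le n$, a \emph{flag of scale $\ell$} is a flag with indices
$\pm\ell,\pm2\ell,\pm4\ell,\dots,\pm n$. It is \emph{adapted} to $W$ if
\begin{equation}\label{eq:adapted}
t\,c(\pm t)\le\ell^2/4,\qquad t=\ell,2\ell,4\ell,\dots,n .
\end{equation}
The only flag of scale $n$ is $F_n=0$, $F_{-n}=V$, and it is adapted to every
$W$.

For $\ell\ge2\ell_0$, a \emph{round} turns a flag of scale $\ell$ into one of
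scale $\ell/2$ as follows.
\begin{enumerate}
\item Produce $F_0$ by the move $(-\ell,0,\ell)$. Insert subspaces $F_{\ell/2}$
and $F_{-\ell/2}$ in the flag by a fixed rule.
\item Perform three \emph{sweeps}. A sweep replaces $F_t$ and $F_{-t}$ for each
$t=2^i$ with $\ell/2\le t\le n/2$, first for all even $i$ and then for all odd
$i$. For $t\ge\ell$ it uses the move $(t/2,t,2t)$ and its dual. For $t=\ell/2$
it uses the move $(0,\ell/2,\ell)$ and its dual.
\item Discard $F_0$.
\end{enumerate}
All these moves satisfy the size conditions of section \ref{sec:flags}. The
move in step (1) gets a new random string. So does each of the six half-sweeps,
and \emph{all moves of a half-sweep use initial segments of that one string}
as their seeds. The inputs of these moves are not changed during the
half-sweep. Hence each seed is independent of the inputs of the move that uses
it.

\begin{lem}\label{lem:round}
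If the flag of scale $\ell$ is adapted to $W$ and all moves of the round succeed
for $W$, then the resulting flag of scale $\ell/2$ is adapted to $W$.
\end{lem}

\begin{proof}
By \eqref{eq:adapted} and Lemma \ref{lem:moves}(2) we have
$c(0)\le\ell/4+\ell/64\le\ell/2$. The space $F_0$ does not change during the
sweeps. Let $I(x)$ be the statement
\[
t\,c(\pm t)\le x\ell^2,\qquad t=\ell/2,\ell,2\ell,\dots,n .
\]
Since $c(\pm\ell/2)\le c(0)$, the statement $I(1/4)$ holds after step (1).

Suppose that $I(x)$ holds with $1/64\le x\le1/4$, and that we replace $F_t$. If
$t\ge\ell$, then $c(t/2)\le\ell^2/(2t)\le t/2$, so Lemma \ref{lem:moves}(1)
applies. The new defect satisfies
\[
t\,c(t)\le t\,c(2t)+\tfrac1{64}\,t\,c(t/2)
\le\Bigl(\frac x2+\frac x{32}\Bigr)\ell^2
\le\Bigl(\frac x2+\frac1{128}\Bigr)\ell^2 .
\]
If $t=\ell/2$, the lemma applies because $c(0)\le\ell/2$, and it gives
$t\,c(t)\le(x/2+1/256)\ell^2$. The same estimates hold for $c(-t)$.

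As $x/2+1/128\le x$, the statement $I(x)$ remains true throughout the sweep, and
$I(x/2+1/128)$ holds at its end. The three sweeps thus take $x$ through the
values
\[
\frac14,\quad\frac{17}{128},\quad\frac{19}{256},\quad\frac{23}{512}.
\]
The last is less than $1/16$, and $I(1/16)$ is \eqref{eq:adapted} at scale
$\ell/2$.
\end{proof}

There are at most $m$ rounds, each with at most $1+6m\le7m$ moves. A union
bound, which needs no independence between the moves, shows that all of them
succeed except with probability $7m^22^{-b}\le\epsilon$. Each round uses seven
random strings. This proves the following.

\begin{cor}\label{cor:rounds}
Let $T\ge0$ satisfy $n2^{-T}\ge\ell_0$. Starting at scale $n$, $T$ rounds give an
explicit random flag of scale $n2^{-T}$, with seed length
$O(Tb(\log b)^{C_1}\log\log n)$. For every $n$-dimensional $W\subset V$ it is
adapted to $W$ with probability at least $1-\epsilon$.
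\end{cor}

\begin{cor}\label{cor:window}
Let $L=\min(\ell_0^2,n)=O(b^4)$. There is an explicit random pair
$F_L\subset F_{-L}$, with seed length $O(b(\log b)^{C_1}\log n\log\log n)$, such
that every $n$-dimensional $W\subset V$ satisfies
\[
W\cap F_L=0,\qquad W+F_{-L}=V
\]
with probability at least $1-\epsilon$.
\end{cor}

\begin{proof}
If $L=n$ there is nothing to do. Otherwise continue the rounds down to scale
$\ell_0$. If the resulting flag is adapted, then \eqref{eq:adapted} gives
$c(\pm L)\le1/4$. Defects are integers, so $c(\pm L)=0$.
\end{proof}

\section{Changing the Ambient Dimension.}
\label{sec:ambient}

Two reductions bring an arbitrary pair $r\le k$ to the situation of section
\ref{sec:window}. The first is the construction of \cite{GR}, taken over an
extension field (cf.\ \cite{FG}).

\begin{lem}\label{lem:GR}
Let $1\le r\le k$ and $0<\epsilon<1$, and let $a$ be the least integer with
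$q^a\ge kr^2/\epsilon$. There is an explicit list of $q^a\le qkr^2/\epsilon$
linear maps $\F^k\to\F^{ar}$ such that every subspace of dimension at most $r$
is mapped injectively by at least a fraction $1-\epsilon$ of them.
\end{lem}

\begin{proof}
Identify $\F^k$ with $V_k$. For $\theta\in\F_{q^a}$ use the map
$f\mapsto(f(\theta),f(\theta^2),\dots,f(\theta^r))$. It is enough to consider a
subspace of dimension exactly $r$. It has a basis $f_1,\dots,f_r$ with degrees
$d_1<\dots<d_r$. In the expansion of $\det(f_j(\theta^i))$ the identity
permutation contributes a polynomial in $\theta$ of degree
$\sum_iid_i\le kr^2$. By the rearrangement inequality all other terms have
smaller degree. So the determinant has at most $kr^2$ zeros.
\end{proof}

For the second reduction let $r\le k'\le n$. Write
$V=\F^{2n}=\F^{k'}\oplus X\oplus Y$ with $\dim X=n-r$. If $W'\subset\F^{k'}$ has
dimension $r$, then $W'\oplus X$ has dimension $n$.

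\begin{lem}\label{lem:pad}
From a subspace $H\subset V$ of codimension at most $n+e$ one can compute a
linear map $E_H\colon\F^{k'}\to\F^{r+e}$ that is injective on every
$W'\subset\F^{k'}$ with $(W'\oplus X)\cap H=0$.
\end{lem}

\begin{proof}
If $H\cap X\ne0$, take $E_H=0$. Otherwise $V/(H+X)$ has dimension at most $r+e$.
Embed it in $\F^{r+e}$ and let $E_H$ be the restriction of the quotient map. If
$w\in W'$ equals $h+x$ with $h\in H$ and $x\in X$, then $h\in(W'\oplus X)\cap H$.
So $h=0$, and then $w=0$.
\end{proof}

\section{The Extractors.}
\label{sec:extractors}

Fix $0<\epsilon<1$. From now on implied constants may depend on $q$ and
$\epsilon$, and we apply sections \ref{sec:window} and \ref{sec:ambient} with
$\epsilon/3$ in place of $\epsilon$. Let $1\le r\le k$ and $e\ge0$, and put
$\rho=16+r\log k$.

Let $A\colon\F^k\to\F^{k'}$, $k'=ar$, be a random member of the list of Lemma
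\ref{lem:GR}. Let $n$ be the least power of two with $n\ge\max(k',4)$, and
decompose $V$ as in Lemma \ref{lem:pad}. Then $n=O(\rho)$ and
$b=O(\log\log\rho)$. Independently of $A$, take $F_L\subset F_{-L}$ from
Corollary \ref{cor:window}.

If $e\ge L$, put $H=F_L$. If $e<L$, choose an independent, uniformly random
linear map
\[
B\colon F_{-L}/F_L\to\F^{L+e},
\]
and let $H\subset F_{-L}$ be the preimage of $\ker B$. In both cases
$\codim H\le n+e$. Our list consists of the matrices $E_HA$, one for each
outcome of the random choices.

Let $W\subset\F^k$ have dimension $r$. With probability at least
$1-\epsilon/3$ the map $A$ is injective on $W$, so that
$\widetilde W=A(W)\oplus X$ has dimension $n$. Given such an $A$, with
probability at least $1-\epsilon/3$ we have $\widetilde W\cap F_L=0$ and
$\widetilde W+F_{-L}=V$. Assume this.

If $e\ge L$, then $\widetilde W\cap H=0$. If $e<L$, note that
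$\widetilde W\cap F_{-L}$ has dimension $L$ and injects into $F_{-L}/F_L$. The map
$B$ is injective on its image with probability
\[
\prod_{i=e+1}^{e+L}(1-q^{-i})\ge\pi_q(e),
\]
and then again $\widetilde W\cap H=0$. By Lemma \ref{lem:pad}, $E_HA$ is therefore
injective on $W$ with probability at least
$(1-\epsilon/3)^2\pi_q(e)\ge\pi_q(e)-\epsilon$.

There are $O(kr^2)$ choices of $A$ and at most $q^{4L^2}$ choices of $B$, where
$L^2=O(b^8)=O(\log\rho)$. Adding the seed length of Corollary \ref{cor:window}
we arrive at
\framed{
\begin{thm}[Extractors]\label{thm:extractors}
Fix a prime power $q$ and $0<\epsilon<1$. For all $1\le r\le k$ and $e\ge0$ there
is an explicit list of $N$ matrices of size $(r+e)\times k$ over $\F_q$ with
success probability at least $\pi_q(e)-\epsilon$, where
\[
\log N\le\log k+O\bigl(\log\rho\,(\log\log\rho)^2(\log\log\log\rho)^{C_1}\bigr),
\qquad\rho=16+r\log k .
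\]
In particular $N\le k^{1+o(1)}$ if $r\le k^{1/(\log\log k)^3}$.
\end{thm}}

The constant $\pi_q(e)$ cannot be increased, whatever the size of the list.
Indeed, a fixed $(r+e)\times k$ matrix is injective on a uniformly random
$r$-dimensional subspace with probability at most
\[
\prod_{i=e+1}^{e+r}(1-q^{-i})\Big/\prod_{i=k-r+1}^{k}(1-q^{-i}),
\]
and this tends to $\pi_q(e)$ as $r$ and $k-r$ tend to infinity. Also, a list
with positive success probability has at least $k/(r+e)$ members, since
otherwise its members have a common nonzero kernel vector. So for $e=0$ and
$r\le k^{1/(\log\log k)^3}$ the size in Theorem \ref{thm:extractors} is optimal
up to a factor $k^{o(1)}$.

\section{The Condensers.}
\label{sec:condensers}

To get polynomial size for all $r$ we stop the rounds early and remove the
remaining defect with Lemma \ref{lem:GR}. Let $k$ be large, keep $A$, $n$, $V$
and $\widetilde W$ as in section \ref{sec:extractors}, and put
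\[
T=\Bigl\lceil\frac{2\log k}{(\log\log k)^3}\Bigr\rceil,\qquad
e=\bigl\lceil r\,k^{-1/(\log\log k)^3}\bigr\rceil+\lceil\log(3/\epsilon)\rceil .
\]
Since $n=O(k\log k)$, the first $T$ rounds have seed length at most
$T(\log\log k)^{2+o(1)}=o(\log k)$.

Suppose first that $n2^{-T}\le\ell_0$. Then the construction of section
\ref{sec:extractors} uses at most $T$ rounds, and $q^{4L^2}=k^{o(1)}$. So it
gives a list of size at most $k^{1+o(1)}r^2$. As
$\pi_q(e)\ge1-2^{-e}\ge1-\epsilon/3$, its success probability is at least
$(1-\epsilon/3)^3\ge1-\epsilon$.

Otherwise let $\ell=n2^{-T}>\ell_0$, and take the flag of scale $\ell$ from
Corollary \ref{cor:rounds}. Let $A'\colon V\to\F^{a'\ell}$ be an independent
random member of the list of Lemma \ref{lem:GR} for subspaces of $V$ of
dimension at most $\ell$. Here $a'=O(\log k)$. Put $H=F_\ell\cap\ker A'$. Then
\[
\codim H-n\le(1+a')\ell=O\bigl(r(\log k)^2\,2^{-T}\bigr),
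\]
which is at most $e$ for large $k$. Again we take the list of all matrices
$E_HA$.

With probability at least $1-2\epsilon/3$ the map $A$ is injective on $W$ and the
flag is adapted to $\widetilde W$. In that case
$\dim(\widetilde W\cap F_\ell)\le\ell/4$ by \eqref{eq:adapted}. With conditional
probability at least $1-\epsilon/3$ the map $A'$ is injective on this
intersection. Then $\widetilde W\cap H=0$, and $E_HA$ is injective on $W$. There
are $O(kr^2)$ choices of $A$, $k^{o(1)}$ seeds for the flag, and
$O(n\ell^2)\le k^{o(1)}r^3$ choices of $A'$. Together the two cases give
\framed{
\begin{thm}[Condensers]\label{thm:condensers}
Fix a prime power $q$ and $0<\epsilon<1$. For all sufficiently large $k$ and all
$1\le r\le k$ there is an explicit list of at most $k^{1+o(1)}r^5$ matrices of
size $(r+e)\times k$ over $\F_q$ with success probability at least $1-\epsilon$,
where
\[
e=\bigl\lceil r\,k^{-1/(\log\log k)^3}\bigr\rceil+\lceil\log(3/\epsilon)\rceil .
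\]
\end{thm}}

\section{The Fields $\F_2$ and $\F_3$.}
\label{sec:binary}

For the two smallest fields the constants are
\[
\pi_2(0)=0.2887\ldots,\qquad\pi_2(1)=0.5775\ldots,\qquad\pi_3(0)=0.5601\ldots .
\]
Take for instance $r=\lfloor2^{\sqrt{\log k}}\rfloor$. Theorem
\ref{thm:extractors} gives $k^{1+o(1)}$ explicit binary $r\times k$ matrices such
that every $r$-dimensional subspace of $\F_2^k$ is mapped isomorphically by more
than $28\%$ of them. With one extra row, or over $\F_3$ with no extra row, a
majority of the matrices are injective on any given $r$-dimensional subspace.

At the other extreme take $k=2r$. Theorem \ref{thm:condensers} gives a binary
list of size $r^{6+o(1)}$, with $r+o(r)$ rows and success probability $0.99$.
With exactly $r$ rows, Theorem \ref{thm:extractors} gives success probability
$0.28$ and size $r^{(\log\log r)^{2+o(1)}}$. This last bound is not polynomial,
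and we do not know how to make it so. One factor $\log\log r$ in the exponent
comes from the shifts of Lemma \ref{lem:bias}. The other comes from the union
bound over the rounds in section \ref{sec:window}. Explicit lists of the size
$O(rk)$ achieved by random matrices also remain to be found.

\end{document}
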